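\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\La}{\Lambda}
\newcommand{\sse}{\subseteq}
\newcommand{\st}{\mathrm{st}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Cont}{\operatorname{Cont}}

\begin{document}

\title[Thompson's Group and Legendrian Surfaces]{Thompson's Group and Legendrian Surfaces\\ \vspace{0.3cm}{\footnotesize -- Absorption, Loops and Concordances --}}
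\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Legendrian 2-sphere in $(\bS^5,\xi_\st)$ for which Thompson's group $V$ embeds in the fundamental group of the space of Legendrian surfaces, and in the Lagrangian concordance monoid. Hence every finite group, and even every countable locally finite group, is a subgroup of both, for one and the same surface. This strengthens a theorem of Casals and Zaslow, in which a given finite group appears as a subquotient and the surface depends on the group. Our loops are formally trivial, and there are examples of every genus. The sphere absorbs a knotted connected summand, and the loops are detected by sheaves of infinite rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Equal connected summands of a Legendrian sphere can be permuted by Legendrian isotopies. This article constructs a sphere on which a summand can also be split into two copies of itself. Splitting and permuting are the two operations which generate Thompson's group $V$.

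\section{Introduction}

Let $\La\sse(\bS^5,\xi_\st)$ be a closed Legendrian surface. Write $\cL(\La)$ for the space of Legendrian surfaces isotopic to $\La$. Write $\bL(\La)$ for the monoid of exact Lagrangian concordances from $\La$ to itself, modulo compactly supported Hamiltonian isotopy. Graphing a loop defines a homomorphism $\gr:\pi_1(\cL(\La))\to\bL(\La)$, see \cite{Cha}. We ask which groups occur inside $\pi_1(\cL(\La))$ and $\bL(\La)$.

For Legendrian links in dimension three, essential loops were found by K\'alm\'an \cite{Kal}, and loops with infinite monodromy by Casals--Gao \cite{CG} and Casals--Ng \cite{CN}. For surfaces, Sabloff--Sullivan \cite{SS} obtained finite cyclic subgroups, Golovko \cite{Gol} spun the loops of \cite{CN}, and Okamoto--Poppr \cite{OP} recently found essential loops of conormal tori. Casals and Zaslow \cite[Theorem 1.6]{CZ} associate to each finite group $\mathbb G$ a surface $\La_{\mathbb G}$ such that $\mathbb G$ is a \emph{subquotient} of $\pi_1(\cL(\La_{\mathbb G}))$ and of $\bL(\La_{\mathbb G})$. They also obtain $\mathrm{PSL}(2,\Z)$ as a subquotient for a link of three spheres \cite[Section 6.2]{CZ}.

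A free group of rank two already has every countable group as a subquotient. To obtain \emph{subgroups} one has to construct the relations as well, and these are 2-parameter families of Legendrian surfaces.

\subsection{Summary of Contributions}
The argument has three parts.

\begin{itemize}
\item[A.] {\bf An Absorbing Legendrian}. Sections \ref{sec:sums} and \ref{sec:absorb} construct a Legendrian arc $k$ and a knotted Legendrian plane $K$, together with a compactly supported isotopy
$$(k\times\R)\#K\;\cong\;(k\times\R)\#K\#K.$$

\item[B.] {\bf Loops from Connected Sums}. Section \ref{sec:loops} shows that this isotopy and the exchange of two copies of $K$ satisfy the relations of $V$.

\item[C.] {\bf Sheaves of Infinite Rank}. The arc $k$ carries a sheaf whose microlocal stalk $L$ satisfies $L\cong L\oplus L\neq0$. Section \ref{sec:detect} uses it to prove that the exchange gives a non-trivial concordance. This suffices, because $V$ is simple.
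\end{itemize}

\subsection{Main Results}
Thompson's group $V$ consists of the homeomorphisms of the Cantor set $\{0,1\}^{\mathbb N}$ which locally replace one finite prefix by another. It is infinite, finitely presented and simple \cite{Hig,CFP}.

\begin{thm}\label{thm:main}
For every $g\geq0$ there is a closed, connected, oriented Legendrian surface $\La_g\sse(\bS^5,\xi_\st)$ of genus $g$ and a homomorphism $\rho:V\to\pi_1(\cL(\La_g))$ such that
$$\gr\circ\rho:V\longrightarrow\bL(\La_g)$$
is injective. In particular, $V$ is a subgroup of both $\pi_1(\cL(\La_g))$ and $\bL(\La_g)$.
\end{thm}

Thus \cite[Theorem 1.6]{CZ} holds with subgroups in place of subquotients, with a surface independent of the group, and with that surface a sphere. Our proof does not use that theorem. Among locally finite groups, the conclusion is optimal:

\begin{cor}\label{cor:finite}
Every countable locally finite group, and so every finite group, is a subgroup of $\pi_1(\cL(\La_g))$ and of $\bL(\La_g)$. A locally finite group embeds in $\pi_1(\cL(\La))$ for some closed Legendrian surface $\La$ if and only if it does so for the sphere $\La_0$.
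\end{cor}

These loops are invisible both to finite quotients and to algebraic topology:

\begin{cor}\label{cor:more}
The following hold for every $g\geq0$.
\begin{itemize}
\item[(i)] The group $\pi_1(\cL(\La_g))$ is not residually finite, and is not linear over any field.
\item[(ii)] $V$ embeds in the contact mapping class group $\pi_0\Cont(\bS^5,\La_g)$ of the pair.
\item[(iii)] The loops in $\rho(V)$ are contractible as loops of formal Legendrian embeddings, and hence as loops of smooth embeddings.
\end{itemize}
\end{cor}

\begin{remark}
We do not know whether every finitely presented group embeds in $\pi_1(\cL(\La))$ for some Legendrian surface. Theorem \ref{thm:main} does not imply this, since $V$ has solvable word problem.\hfill$\Box$
\end{remark}

Several ideas are borrowed. Sliding one summand through another is the mechanism of Budney's little cubes action on long knots \cite{Bud07}; see \cite{FMP} for parametric connected sums of Legendrian knots. Thompson's groups are described through idempotent objects by Fiore--Leinster \cite{FL}. Legendrians whose Chekanov--Eliashberg algebra has representations only in infinite dimension appear in \cite{Siv,DRG}. The new geometric input is the isotopy in (A).

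\medskip
\noindent{\bf Basic Notation and Conventions.} We work in $J^1\R^2\cong\bS^5\setminus\{\infty\}$, with contact form $\alpha=dz-p\,dx-q\,dy$ and fronts in $(x,y,z)$-space. Contact embeddings preserve coorientations. Local models are made small by the contact \emph{dilations} $(x,y,z,p,q)\mapsto(\epsilon x,\epsilon y,\epsilon^2z,\epsilon p,\epsilon q)$. A Legendrian is \emph{graded} if it is equipped with a $\Z$-valued Maslov potential, larger by one on the upper branch of a cusp. A grading determines an orientation, and is carried along by isotopies.

A \emph{sheaf} is an object of the bounded derived category of sheaves of vector spaces over a field $\F$, with no finiteness condition on stalks. As in \cite{STZ,CZ}, jet spaces are identified with downward codirections, so that $\F_{\{z>f\}}$ and $\F_{\{z\leq f\}}$ are microsupported on the 1-jet of $f$. Accordingly, the region between two graphs $f^-\leq f^+$ always means $\{f^-<z\leq f^+\}$. Besides the standard estimates of \cite[Chapter 5]{KS}, we use two facts.

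\begin{itemize}
\item[(S1)] Let $\Phi_t$ be a contact isotopy of the cosphere bundle of $M$, supported over a compact set $A\sse M$. If $F$ is microsupported on $\La$, then there is a sheaf microsupported on $\Phi_1(\La)$ which is isomorphic to $F$ on $M\setminus A$ \cite[Section 3]{GKS}.
\item[(S2)] Near a cusp of a front, a sheaf microsupported on the Legendrian and vanishing outside the cusp is a constant sheaf on the region between the two branches \cite[Section 3]{STZ}. Hence, if two such cusps have isomorphic stalks inside, and we join them by a band through a region where the sheaf vanishes, then the sheaf extends as a constant sheaf on the band.
\end{itemize}

\section{Connected Sums and Meridians}\label{sec:sums}

This section sets up connected sums of \emph{linked} Legendrian surfaces and defines the plane $K$. Throughout, $Y\sse J^1\R^2$ is a contractible open set, and $\La\sse Y$ is a properly embedded graded Legendrian surface with finitely many components. All isotopies are compactly supported in $Y$.

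\subsection{Bridges}
A \emph{chart} for $\La$ is the germ at the origin of a contact embedding $J^1\R^2\to Y$ which pulls $\La$ back to the zero section.

\begin{lemma}\label{lem:charts}
Two charts centered on the same component, both compatible with its orientation, are related by a contact isotopy which preserves $\La$.
\end{lemma}

\begin{proof}
By the Legendrian neighborhood theorem we may assume that the centers agree. The charts then differ by a germ $\phi$ of contactomorphism which preserves the origin and the oriented zero section. Conjugate $\phi$ by dilations and let $\epsilon\to0$. The limit is determined by $d\phi|_{\xi_0}$, a conformally symplectic map preserving an oriented Lagrangian plane, and such maps form a connected group. We obtain a path of charts. Its contact Hamiltonian vanishes on $\La$, and cutting it off gives the isotopy.
\end{proof}

Let $\Sigma_0$ be the Legendrian with front $z=\pm(x^2-1)^{3/2}$, and let $\gamma_0$ be the isotropic arc $\{|x|\leq1,\ y=z=p=q=0\}$. Add a thin strip around $[-1,1]\times\{0\}$ to the planar region $\{x^2\geq1\}$, and extend the two sheets over it, with cusp edges along its sides. This \emph{neck} can be added inside any neighborhood of $\gamma_0$, symmetrically in $y$. It is the model for Legendrian 0-surgery \cite[Section 4]{DR}.

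\begin{definition}
A \emph{bridge} for $\La$ is the germ along $\gamma_0$ of a contact embedding $\iota$ into $Y$, with $\iota^{-1}(\La)=\Sigma_0$, which sends the ends of $\gamma_0$ to different components. The connected sum along $\iota$ is obtained by inserting the neck. The bridge is \emph{graded} if the grading of $\La$ extends over the neck.\hfill$\Box$
\end{definition}

The next lemma is a graded variant of Dimitroglou Rizell's result that connected sums are well defined \cite[Section 4]{DR}.

\begin{lemma}\label{lem:sum}
The components of $\La$ can be joined, in the pattern of a tree, by disjoint graded bridges. Up to Legendrian isotopy, the resulting connected surface $\#\La$ depends only on the graded isotopy class of $\La$.
\end{lemma}

\begin{proof}
Twisting the rank-two conformal symplectic normal bundle of a bridge $d$ times changes the Maslov index across the neck by $2d$. For existence, join two components by a bridge compatible with their orientations. The discrepancy between the gradings is then even, and twisting removes it.

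Next, consider two graded bridges between the same two components. Each preserves orientations at both ends or reverses them at both, and after composing with $y\mapsto-y$ we may assume the former. By Lemma \ref{lem:charts}, we may assume that the bridges agree near their ends. The complement $Y\setminus\La$ is simply connected, as $\La$ has codimension three, and $\pi_2(S^4,S^3)=0$. The two core arcs are therefore formally isotopic as isotropic arcs, relative to their ends. They are subcritical, so the $h$-principle \cite[Section 12.4]{EM} makes them isotopic through isotropic arcs in $Y\setminus\La$, relative to their ends.

We may thus assume that the arcs coincide. By the isotropic neighborhood theorem \cite[Section 2.5]{Gei}, the two germs now differ up to isotopy by $d$ twists of the normal bundle. Both are graded, so $d=0$. Hence the bridges are isotopic, and so are the connected sums.

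Finally, given two trees of bridges, make all the bridges disjoint by general position. One spanning tree is turned into the other by exchanging one edge at a time. At each exchange, first sum along the common bridges and then apply the previous case. Invariance under isotopies of $\La$ follows from the isotopy extension theorem.
\end{proof}

\subsection{Meridians}
A \emph{saucer} is a Legendrian sphere with front $z=c\pm u\,h^{3/2}$ over a disk $\{h\geq0\}$. Here $c,u,h$ are smooth functions of $(x,y)$, $u>0$, and $0$ is a regular value of $h$. Suppose that $z=\ell(x,y)$ is a sheet of the front of $\La$. A \emph{cap} through this sheet is a piece of the upper sheet of a saucer of the form
$$z=\ell(x,y)+\delta-(x-x_0)^2-(y-y_0)^2,$$
over a disk centered at $(x_0,y_0)$ of radius slightly larger than $\sqrt\delta$, which meets no other sheet.

\begin{definition}
The model meridian is a saucer which lies in $\{z<0\}$, except for one cap through $\{z=0\}$. A \emph{meridian} of $\La$ is the image of a small model meridian under a chart. We denote it by $m_j$ when it is graded so that, in the chart, the potential of the upper sheet exceeds that of the zero section by $j$.\hfill$\Box$
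\end{definition}

By Lemma \ref{lem:charts}, a meridian $m_j$ can be moved to any other point of the same component, in the complement of $\La$, and it remains an $m_j$. Several meridians can be moved one at a time.

\begin{lemma}\label{lem:split}
Let $S$ be a saucer whose upper sheet has potential $0$. Suppose that $S$ lies strictly below the front of $\La$, except for $r$ small disjoint caps through sheets of potentials $\mu_1,\ldots,\mu_r$. Then $S$ is isotopic, in the complement of $\La$, to a sum of meridians $m_{-\mu_1},\ldots,m_{-\mu_r}$ along graded bridges.
\end{lemma}

\begin{proof}
Shrink the disk $\{h\geq0\}$, through disks $\{h_t\geq0\}$ containing the projections of the caps, to a union of $r$ small disks around the caps and $r-1$ thin strips. For each $t$, consider the pairs $(c,u)$ whose saucer has the given caps and otherwise lies strictly below the front of $\La$. They form a non-empty convex set, so they can be chosen smoothly in $t$, with any prescribed initial and final values. All these saucers are disjoint from $\La$, because a cap meets its sheet transversely. For the final value, take a meridian over each small disk and a neck over each strip.
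\end{proof}

\subsection{The Plane $K$}
Let $P_0\sse J^1\R^2$ be the zero section, with potential $0$. We define
$$K:=\#(P_0\cup m_0\cup m_{-1}).$$
This is a Legendrian plane which agrees with $P_0$ outside a compact set.

\begin{lemma}\label{lem:K}
For a suitable front of $K$, there are sheaves $G_0,G_1$ microsupported on $K$ and equal to $\F_{\{z>0\}}$ outside a compact set, and a point $v\in\R^3$, such that $(G_0)_v\neq0$ and $(G_1)_v=0$.
\end{lemma}

\begin{proof}
Let $R_j$ be the region between the two sheets of $m_j$. The set $R_0\cap\{z>0\}$ is closed in $\{z>0\}$ and open in $R_0$. This gives a morphism $\tau:\F_{\{z>0\}}\to\F_{R_0}$ which is an isomorphism at each point $v$ of that set. Put
$$G_0=\F_{\{z>0\}}\oplus\F_{R_0}[-1]\oplus\F_{R_{-1}}[-2],\qquad G_1=\operatorname{Cone}(\tau)[-1]\oplus\F_{R_{-1}}[-2].$$
These sheaves are microsupported on $P_0\cup m_0\cup m_{-1}$ and have the required stalks at $v$.

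It remains to join the components. Away from the meridians, create a pair of swallowtails on $P_0$; in a slice, this is a Reidemeister I move with its triangle below the strand. Then do the same on the new bottom sheet, and carry the sheaves along by (S1). We obtain cusp edges with potentials $(-1,0)$ and $(-2,-1)$, enclosing stalks $\F[-1]$ and $\F[-2]$. They border the lower region, where both sheaves vanish. Join them by necks in this region to the cusp edges of $m_0$ and $m_{-1}$, respectively. The necks are graded, and both sheaves extend over them by (S2).
\end{proof}

\section{An Absorbing Legendrian}\label{sec:absorb}

In this section we construct the arc $k$ and the splitting isotopy. The front of $k$ will contain a horizontal corridor, whose floor has two strands at one end and four at the other, as in Figure \ref{fig:floor}. A saucer which pierces the floor can be carried from one end to the other.

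\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[thick,blue] (-6,0.5)--(-4,-0.5) to[out=-27,in=180] (-2,-0.7) to[out=0,in=180] (1.2,0);
\draw[thick,blue] (-6,-0.5)--(-4,0.5) to[out=27,in=180] (-2,0.7) to[out=0,in=180] (1.2,0);
\draw[thick,red] (-1.2,0) to[out=0,in=180] (2,0.7) to[out=0,in=153] (4,0.5)--(6,-0.5);
\draw[thick,red] (-1.2,0) to[out=0,in=180] (2,-0.7) to[out=0,in=207] (4,-0.5)--(6,0.5);
\draw[thick,green!55!black] (-1.2,0.13) to[out=0,in=180] (2,0.83) to[out=0,in=169] (4,0.2)--(6,-0.2);
\draw[thick,green!55!black] (-1.2,0.13) to[out=0,in=180] (2,-0.57) to[out=0,in=191] (4,-0.2)--(6,0.2);
\draw[dashed] (-5.7,-1.2) parabola bend (-5,1.7) (-4.3,-1.2);
\draw[dashed] (4.3,-1.2) parabola bend (5,1.7) (5.7,-1.2);
\draw[->] (-4,1.6)--(4,1.6);
\node[blue] at (-2.5,-1.1) {$A$};
\node[red] at (2.5,-1.1) {$B$};
\node[green!55!black] at (2,1.12) {$C$};
\end{tikzpicture}
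\caption{A schematic picture of the floor of the corridor. The dashed curves are slices of the upper sheet of the moving saucer.}
\label{fig:floor}
\end{figure}

\subsection{The Arc $k$}
Let $L$ be a vector space of countably infinite dimension.

\begin{prop}\label{prop:arc}
There are an embedded graded Legendrian arc $k\sse J^1[0,\infty)$ with front in $\{z>0\}$, a sheaf $F_k$ microsupported on $k$, and numbers $7\leq a_-<a_+$, with the following properties.
\begin{itemize}
\item[(a)] Over $[0,4]$ the front consists of two horizontal segments, which contain the ends of $k$. There, $F_k$ is the constant sheaf with stalk $L$ on the region between them.
\item[(b)] Inside $[a_--2,a_++2]\times(0,3)$, the front lies in $\{z<1\}$ and has slopes $|p|<1$.
\item[(c)] Inside $[a_\pm-2,a_\pm+2]\times(0,3)$, the front consists of lines tangent to the parabola $z=\frac12-(x-a_\pm)^2$ at distinct points within $\frac1{10}$ of $a_\pm$. For $a_-$ there are two lines, with potentials $0,1$. For $a_+$ there are four, with potentials $0,0,1,1$.
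\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a clasp.} For $|x|\leq3$ and $\theta\in S^1$, let
$$f(x,\theta)=\tfrac12+\tfrac1{10}(\sin2\theta+x\sin\theta)\in(0,1).$$
Solving $\partial_\theta f=0$ shows that $f$ is a generating family for the Legendrian curve
$$x=-\frac{2\cos2\theta}{\cos\theta},\qquad z=\frac12+\frac{\sin^3\theta}{5\cos\theta},\qquad p=\frac{\sin\theta}{10}.$$
This curve is embedded: two distinct parameters with the same $p$ give opposite values of the vector $(x,z-\frac12)$, which never vanishes. It consists of an arc $A=\{\cos\theta<0\}$, with a right cusp at $x=2$, and an arc $B=\{\cos\theta>0\}$, with a left cusp at $x=-2$. Give the lower branches $A^-,B^-$ potential $0$, and the upper branches $A^+,B^+$ potential $1$.

Let $\pi$ be the projection which forgets $\theta$, and set
$$F_B=R\pi_!\,\F_{\{f<z\leq f+3\}}[1].$$
By \cite[Proposition 5.4.4]{KS}, this sheaf is microsupported on $A\cup B$ and its translate by $3$ in the $z$-direction. We grade the translate by adding one to the potential. For $2<|x|\leq3$, the only critical values of $f(x,\cdot)$ are its minimum $f^-(x)$ and its maximum $f^+(x)$. As $z$ increases, the fiber of $\{f<z\leq f+3\}$ is in turn empty, an open interval, the circle, a closed interval, and empty. Therefore, over these values of $x$,
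\begin{equation}\label{eq:strips}
F_B\cong\F_{\{f^-<z\leq f^-+3\}}\oplus\F_{\{f^+<z\leq f^++3\}}[1].
\end{equation}
Indeed, the fibers give these cohomology sheaves. The complex splits because, after straightening the strands, it is pulled back from the $z$-line, where $\operatorname{Ext}^2$ between constructible sheaves vanishes.

Let $C$ be a small upward translate of $B$, with the same potentials. It is disjoint from $A$ and $B$. A planar isotopy, preserving the fronts of $A$ and its translate, turns $F_B$ into a sheaf $F_C$ with the same properties for $A\cup C$.

\emph{Step 2: closing up.} By \eqref{eq:strips}, near $x=\pm3$ the sheaves $F_B$ and $F_C$ are sums of constant sheaves on strips. Two strips, with lower edges $A^\pm$, leave to the left. Four strips, with lower edges $B^\pm,C^\pm$, leave to the right. Prolong each strip independently, as the region between two graphs in $\{z>0\}$, and end it at a cusp in $\{|x|>10\}$. The sheaves extend as direct sums, however the strips cross each other.

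We choose the prolongations as follows. Over $|x|\leq10$, the upper edges stay in $\{z>3\}$, and the lower edges stay in $\{z<1\}$ with slopes $|p|<1$. Over $|x\mp7|\leq2$, the lower edges are the lines required by (c), with $a_\pm=\pm7$. Somewhere in $\{|x|>10\}$, the upper edge of each of the strips of $A^-,B^-,C^-$ is the topmost strand. A generic such choice gives an embedded graded link with three components, containing $A$, $B$ and $C$ respectively. It supports the sheaf $L\otimes(F_B\oplus F_C)$.

\emph{Step 3: joining the components.} Perform a Reidemeister I move, with its triangle above the strand, on each of the three topmost strands just chosen. Each triangle has a left and a right cusp, with potentials $(1,2)$, bordering the unbounded region. The stalks inside the triangles are
$$(L\oplus L)[1],\qquad L[1],\qquad L[1],$$
and these are isomorphic. Order the triangles from left to right. Join the right cusp of each of the first two to the left cusp of the next, by a band running above the rest of the front. The result is a graded knot, and the sheaf extends to it by (S2).

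Finally, open the left cusp of the first triangle into a band which runs to the left, past the rest of the front, and ends in two horizontal segments of length $4$. Translate in $x$ so that they end at $x=0$, and shift the sheaf by $[-1]$.
\end{proof}

\subsection{The Splitting Isotopy}
Let $Z=k\times\R$ be the Legendrian surface whose front is the product of the front of $k$ with the $y$-axis. Let $P$ be its lower horizontal sheet over $\{0\leq x\leq4\}$.

\begin{definition}
The space $\cE$ consists of the pairs $(E,l)$, where $l\geq0$ and $E$ is a Legendrian surface which agrees with $Z$ outside a compact subset of $\{x>1,\ 0<y<l\}$. Juxtaposition in the $y$-direction, with addition of the lengths $l$, makes $\cE$ a topological monoid. We let $X\in\cE$ be the element of length one obtained by inserting a small copy of $K$ in the sheet $P$, at $(x,y)=(3,\frac12)$.\hfill$\Box$
\end{definition}

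Paths and homotopies in $\cE$ are smooth families with a common compact support.

\begin{thm}\label{thm:absorb}
There is a path $s$ in $\cE$ from $X$ to $X^2$ whose surfaces all agree with $Z$ outside a compact subset of $\{x>2\}$.
\end{thm}

\begin{proof}
We apply Section \ref{sec:sums} in $Y=\{x>2\}$, where $Z$ is connected. Fix a saucer over the disk of radius $3$, whose upper sheet has potential $0$ and equals $z=-x^2-y^2$ over the disk of radius $2$, and whose remaining part lies in $\{z\leq-4\}$. Let $S_{a,t}$ be its translate by $(a,0,t)$. For $t\leq2$, the front of $S_{a,t}$ can meet that of $Z$ only along the paraboloid
$$z=t-(x-a)^2-y^2,\qquad |x-a|<\sqrt2.$$
The Legendrians $S_{a,t}$ and $Z$ are disjoint unless their fronts are tangent somewhere. We exclude tangencies in two cases.

First, let $t=2$ and $a_-\leq a\leq a_+$. By Proposition \ref{prop:arc}(b), the fronts meet only in $\{z<1\}$. There the paraboloid has gradient of norm greater than $2$, and the sheets of $Z$ have gradient of norm less than $1$.

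Second, let $a=a_\pm$ and $\frac12<t\leq2$. Let $\ell_i$ be the line in Proposition \ref{prop:arc}(c) with point of tangency $x_i$. The height of the paraboloid above the corresponding sheet is
\begin{equation}\label{eq:cap}
\big(t-(x-a)^2-y^2\big)-\ell_i(x)=\big(t-\tfrac12\big)-(x-x_i)^2-y^2,
\end{equation}
and zero is a regular value of this function.

Take $\delta>0$ small and put $S_\pm=S_{a_\pm,\frac12+\delta}$. By the two cases, raising $S_-$, translating it and lowering it again is a graded isotopy from $S_-$ to $S_+$ in the complement of $Z$. By \eqref{eq:cap}, the saucer $S_\pm$ lies below the front of $Z$, except for one small cap through each of the sheets $\ell_i$. Lemmas \ref{lem:sum} and \ref{lem:split} now give
$$\#(Z\cup m_0\cup m_{-1})\cong\#(Z\cup S_-)\cong\#(Z\cup S_+)\cong\#(Z\cup m_0\cup m_{-1}\cup m_0\cup m_{-1}).$$
Since $Z$ is connected, the meridians can be moved to any positions on $P$. By Lemma \ref{lem:sum}, the first surface is then isotopic to $X$ and the last to $X^2$. The whole isotopy is compactly supported in $Y$. It becomes a path in $\cE$ once we enlarge the length and translate in $y$, undoing both at the end.
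\end{proof}

\section{Thompson's Group and Legendrian Loops}\label{sec:loops}

In this section we construct the homomorphism $\rho$. The fundamental groupoid of $\cE$ is a strict monoidal groupoid. We write $\otimes$ for its product on morphisms, and compose from right to left.

\subsection{Exchanging Summands}
Let $(E,l)\in\cE$ differ from $Z$ only in $\{x>2\}$. We define a path $\beta_E$ from $XE$ to $EX$ by translating the copy of $K$ along the flat sheet $P$. First move it to $(\frac32,\frac12)$. Then move it to $(\frac32,l+\frac12)$, while translating $E$ back by one unit. Finally move it to $(3,l+\frac12)$.

The loop $\sigma:=\beta_X$ at $X^2$ is a half-twist of the two copies of $K$. We write $\sigma_i:X^n\to X^n$ for $\sigma$ applied to the factors $i,i+1$, and $s_i:X^n\to X^{n+1}$ for $s$ applied to the factor $i$.

\begin{prop}\label{prop:relations}
The following relations hold in the fundamental groupoid of $\cE$:
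$$\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\qquad\sigma^2=1,\qquad s_1\sigma=\sigma_2\sigma_1s_2,\qquad s_2\sigma=\sigma_1\sigma_2s_1.$$
\end{prop}

\begin{proof}
A motion of small disjoint disks in $P$, by translations, induces a motion of copies of $K$. The first relation and the identity $\beta_{X^2}=\sigma_2\sigma_1$ therefore follow from the corresponding identities between braids. The path $\beta_E$ depends continuously on $E$. Letting $E$ run along $s$ gives $(s\otimes1)\beta_X=\beta_{X^2}(1\otimes s)$, which is the third relation. The fourth follows from the second and the third.

It remains to contract $\sigma^2$. Identify $P$ locally with the zero section $P_0$. The loop $\sigma^2$ is freely homotopic to the following one. A copy of $K$, supported over the interior of a disk $D$, stays fixed. A much smaller copy travels by translations around the boundary of a larger disk $D'$.

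Choose a diffeomorphism $P_0\to K$ which is the identity outside $D$. By the relative Legendrian neighborhood theorem, it extends to a contact embedding $\phi$ of a thin neighborhood $N$ of $P_0$, equal to the identity over the complement of $D$. Let $K^\epsilon_w$ be the plane $K$, dilated by $\epsilon$ and translated to $w\in D'$. For small $\epsilon$, all these planes lie in $N$. The family $\phi(K^\epsilon_w)$, $w\in D'$, is then a disk of embedded Legendrian planes, whose restriction to $\partial D'$ is our loop. It stays close to the fixed copy of $K$ and to $P$, so it defines a null-homotopy in $\cE$.
\end{proof}

\subsection{The Homomorphism}
The next lemma is the symmetric version of the construction in \cite{FL}.

\begin{lemma}\label{lem:V}
There is a homomorphism $V\to\pi_1(\cE,X^2)$ whose image contains $\sigma$.
\end{lemma}

\begin{proof}
An element of $V$ is represented by a triple $(T,\pi,T')$, where $T,T'$ are rooted binary trees with $n$ leaves and $\pi\in S_n$. An \emph{expansion} splits the leaf $i$ of $T$ and the leaf $\pi(i)$ of $T'$, and replaces $\pi$ by the permutation $\pi^{(i)}\in S_{n+1}$ with the $i$th strand doubled. Two triples represent the same element exactly when they are related by expansions and their inverses \cite{CFP}.

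Operations on different factors of $X^n$ commute in a monoidal groupoid. Hence applying $s$ at each branching of $T$ gives a well-defined morphism $s_T:X\to X^n$. For the same reason, and by the first two relations of Proposition \ref{prop:relations}, the $\sigma_i$ define a homomorphism $S_n\to\pi_1(\cE,X^n)$. We claim that
$$s_{\pi(i)}\,\pi=\pi^{(i)}s_i.$$
If this holds for two permutations and all $i$, then it holds for their product. For $\pi=\sigma_j$, it is one of the last two relations if $i\in\{j,j+1\}$, and otherwise it says that operations on different factors commute. This proves the claim.

Thus $s_{T'}^{-1}\,\pi\,s_T\in\pi_1(\cE,X)$ is unchanged by expansions, and we have a map $V\to\pi_1(\cE,X)$. It is a homomorphism, because any two elements have representatives $(T,\pi,T')$ and $(T',\pi',T'')$. The exchange of the two halves of the Cantor set is sent to $s^{-1}\sigma s$. Now change the base point along $s$.
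\end{proof}

We close up the surfaces in $\cE$ by spinning. Given $(E,l)$, regard $x$ as the radial coordinate and $y/(1+l)\in[0,2\pi]$ as the angular coordinate of a plane. By Proposition \ref{prop:arc}(a), the front is smooth at the axis, and it defines a closed Legendrian surface in $J^1\R^2$. Over the unit disk, this front consists of two horizontal sheets which do not depend on $E$. Remove $g$ small disks from the unit disk, and join the two sheets by cusp edges along their boundaries.

We have obtained a continuous map from $\cE$ to the space of closed Legendrian surfaces. Let $\La_g$ be the image of $X^2$. As $k$ is an arc and $K$ is a plane, $\La_g$ is connected and oriented, of genus $g$. Lemma \ref{lem:V} yields the homomorphism
$$\rho:V\longrightarrow\pi_1(\cL(\La_g)).$$

\section{Sheaves and Lagrangian Concordances}\label{sec:detect}

In this final section we show that $\gr(\sigma)$ is non-trivial, and deduce the results of the introduction.

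\subsection{An Obstruction for Concordances}
The following is a consequence of \cite{GKS}. For the general action of Lagrangian cobordisms on sheaves, see \cite{Li}.

\begin{prop}\label{prop:conc}
Let $\La\sse J^1\R^2$ be a closed connected Legendrian surface, and let $F$ be a sheaf microsupported on $\La$. Let $\lambda$ be a loop of Legendrians in $J^1\R^2$, based at $\La$, obtained by moving the front by a compactly supported isotopy of $\R^3$ from the identity to $\psi$. If $\gr(\lambda)=1$ in $\bL(\La)$, then $\psi_*F\cong F$.
\end{prop}

\begin{proof}
The symplectization of $J^1\R^2$ has Liouville form
$$r\alpha=d(rz)-(rp\,dx+rq\,dy+z\,dr),\qquad r>0,$$
and is thereby identified with $T^*(\R^2\times\R_{>0})$. A Lagrangian on which $r\alpha=dh$ lifts to a Legendrian in $J^1(\R^2\times\R_{>0})$, with height $w=rz-h$.

Parametrize the isotopy as $\psi_r$, $r>0$, equal to the identity for small $r$, equal to $\psi$ for large $r$, and slowly varying in $\log r$. Let $\Sigma$ be the front of $\La$. Then $\gr(\lambda)$ is the Lagrangian projection of the Legendrian with front
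\begin{equation}\label{eq:front}
\{(x,y,r,w):\ (x,y,w/r)\in\psi_r(\Sigma)\}.
\end{equation}
Indeed, this projection is the graph of the loop, with the small displacement in the Reeb direction which makes it Lagrangian. Its primitive $h$ vanishes on both ends. The front \eqref{eq:front} is the image of $\Sigma\times\R_{>0}$ under a diffeomorphism of $\R^3\times\R_{>0}$. Transporting the pull-back of $F$ gives a sheaf $\mathcal F$ microsupported on the lift of $\gr(\lambda)$. In the coordinate $z=w/r$, it restricts to $F$ for small $r$ and to $\psi_*F$ for large $r$.

Suppose that a compactly supported Hamiltonian isotopy of the symplectization of $\bS^5$ takes $\gr(\lambda)$ to the cylinder over $\La$. The moving Lagrangians project to a compact subset of $\bS^5$ of measure zero. After applying a contactomorphism supported near $\infty$, we may assume that this subset misses $\infty$. The Lagrangians have primitives vanishing on both ends, so their lifts form a compactly supported Legendrian isotopy in $J^1(\R^2\times\R_{>0})$.

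By (S1), there is a sheaf $\mathcal F'$ microsupported on the lift of the cylinder which agrees with $\mathcal F$ for small and for large $r$. In the coordinates $(x,y,z,r)$, the microsupport of $\mathcal F'$ has no $dr$-component. Hence $\mathcal F'$ is pulled back from $\R^3$ \cite[Propositions 5.4.5 and 2.7.8]{KS}, and its restrictions $F$ and $\psi_*F$ are isomorphic.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Spin the sheaf $F_k$ around the axis. Over the unit disk, use the constant sheaf with stalk $L$ on the region between the two sheets, which makes sense for every $g$. Near the sheet $P$, the resulting sheaf is $L\otimes\F_{\{z>0\}}$, with $z$ measured from $P$. The two copies of $K$ in $\La_g$ lie in two small disjoint boxes. Replace the sheaf by $L\otimes G_0$ in the first box and by $L\otimes G_1$ in the second. By Lemma \ref{lem:K}, this gives a sheaf $F$ microsupported on $\La_g$.

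The loop $\sigma$ is induced by an isotopy of $\R^3$ supported near $P$, whose final map $\psi$ exchanges the two boxes. At the point $v$ of the first box,
$$F_v=L\otimes(G_0)_v\neq0,\qquad(\psi_*F)_v=L\otimes(G_1)_v=0.$$
Proposition \ref{prop:conc} gives $\gr(\sigma)\neq1$. By Lemma \ref{lem:V}, $\gr\circ\rho$ is therefore a non-trivial homomorphism from $V$ to the group of units of $\bL(\La_g)$. Since $V$ is simple, it is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Every countable locally finite group embeds in $V$ \cite{Hig}, and we recall why. Write the group as an increasing union of finite groups $H_i$, with $H_0$ trivial. Suppose that $H_i\sse V$ acts freely, with a clopen fundamental domain. Cut this domain into $[H_{i+1}:H_i]$ non-empty clopen pieces. Any two non-empty clopen sets are identified by prefix replacements, so the action extends to one of $H_{i+1}$ with the same properties.

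The first claim now follows from Theorem \ref{thm:main}. For the second, $\cL(\La)$ is second countable and locally contractible, so its fundamental group is countable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:more}]
(i) An infinite simple group is not residually finite, whereas finitely generated linear groups are, by Mal'cev's theorem.

(ii) Isotopy extension gives an exact sequence
$$\pi_1\Cont(\bS^5)\longrightarrow\pi_1(\cL(\La_g))\longrightarrow\pi_0\Cont(\bS^5,\La_g).$$
The first group is abelian, and $V$ has no non-trivial abelian normal subgroup.

(iii) The surfaces in the component of $X^2$ have parametrizations by $Z$ which are standard outside a compact set. These are unique up to contractible choice, by Smale's theorem on diffeomorphisms of the disk. So $\rho$ lifts to parametrized embeddings. As $V$ is simple, it suffices to show that one non-trivial element is formally contractible.

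We take the 3-cycle $[\sigma_1,\sigma_2]$, which is a commutator of loops of Legendrian planes that are standard outside a compact set. The space of formal Legendrian planes with this behavior is an $H$-space under juxtaposition. Every such plane in $\R^5$ is smoothly unknotted, see \cite{Bud08}, and the formal structures on the standard plane form a double loop space. Hence the components of this $H$-space form a group, and each of them has abelian fundamental group. The commutator is therefore formally contractible. After a dilation, the contraction fits in a small ball centered on $P$.
\end{proof}

\begin{remark}
Sheaves of rank one suffice if the surface may depend on the finite group. Replace $k$ by an arc with a single cusp, and $L$ by $\F$. The group $S_n$ still maps to loops at the sphere obtained from $X^n$, and it faithfully permutes the $2^n$ sheaves built from $G_0$ and $G_1$. By Proposition \ref{prop:conc}, it embeds in the concordance monoid of that sphere. In contrast, $V$ acts trivially on every finite set, so it cannot be detected by the $\F_q$-points of the flag moduli spaces of \cite{CZ}.\hfill$\Box$
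\end{remark}

\end{document}
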